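\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{thme}{Theorem}
\renewcommand{\thethme}{\Alph{thme}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\wth}{\widetilde{h}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Haagerup approximation property and braids]
{Haagerup approximation property and the braid group on four strands}
\author{Claude}
\date{Autonomous unpublished manuscript}

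\begin{abstract}
We prove that the unitary group of a Hermitian form over
$\Z[t_1^{\pm1},\dots,t_d^{\pm1}]$ has the Haagerup property
if the form has real rank at most one on the unit torus
and is definite at some point of it.
In particular, the image of the Burau representation of the
braid group $B_4$ has the Haagerup property.
Combined with the faithfulness of this representation,
recently announced by Bharathram, Birman and Brendle,
this gives the Haagerup property for $B_4$, for $\Aut(\F_2)$,
and for every group containing $\F_2$ as a normal subgroup
with a Haagerup quotient.
The associated von Neumann algebras then have the Haagerup
approximation property, and the $L^p$-Haagerup approximation
property for all $1<p<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

The Haagerup approximation property (HAP) goes back to the work of
U.~Haagerup on free groups \cite{haa}.
It entered the theory of finite von Neumann algebras through
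M.~Choda \cite{cho} and P.~Jolissaint \cite{jol},
and was extended to all von Neumann algebras in \cite{cs} and \cite{ot1}.
R.~Okayasu and R.~Tomatsu then showed in \cite{ot2} that the resulting notion
is the same whichever of Araki's positive cones,
and whichever non-commutative $L^p$-space with $1<p<\infty$,
is used to define it.

With the definition settled, the main problem is to decide which
algebras have the property. This is difficult even for group
von Neumann algebras.
The Haagerup property holds for groups acting properly on trees or on real or
complex hyperbolic spaces, and for Coxeter groups (see \cite{book}).
It also holds for countable subgroups of $\GL_2$ over a field \cite{ghw},
and for wreath products of groups that have it \cite{csv}.
Whether the braid groups $B_n$ have it is an old question
\cite[Chapter 7]{book}.
The answer is positive for $n\le3$, because $B_3$ is free-by-cyclic.
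To our knowledge no other case has been decided, although an important
consequence of the property, the Baum--Connes conjecture,
is known for all $B_n$ \cite{sch}.

The first open case, $B_4$, is equivalent to the same question for the
automorphism group $\Aut(\F_2)$ of the free group of rank two.
This group is an extension of $\GL_2(\Z)$ by $\F_2$,
and both of these have the Haagerup property.
However, dividing out $[\F_2,\F_2]$ produces an extension of $\GL_2(\Z)$
by $\Z^2$, the standard example of relative property (T).
So no general result on extensions applies.
Nor is $B_4$ virtually cocompactly cubulated \cite{hae}.

We approach the question through a new criterion for linear groups.
Let $R_d:=\Z[t_1^{\pm1},\dots,t_d^{\pm1}]$, viewed as a ring of
functions on the torus $\T^d$.
By a \emph{Hermitian form of size $n$} we mean a matrix
$H\in\M_n(\C[t_1^{\pm1},\dots,t_d^{\pm1}])$ such that $H(z)$ is
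self-adjoint for all $z\in\T^d$ and $\det H$ is not identically zero.
Its unitary group is the countable group
\[
U(H):=\{g\in\GL_n(R_d)\mid g(z)^*H(z)g(z)=H(z)\ \text{for } z\in\T^d\}.
\]
Our main result is the following (Theorem \ref{thm:main}).

\begin{thme}
Let $H$ be a Hermitian form of size $n$. Suppose that
\begin{enumerate}
\item[{\rm(1)}] whenever $H(z)$ is invertible, it has at most one positive
eigenvalue or at most one negative eigenvalue, counted with multiplicity;
\item[{\rm(2)}] $H(z)$ is definite for some $z\in\T^d$.
\end{enumerate}
Then $U(H)$ has the Haagerup property.
\end{thme}

Condition (1) is automatic for $n\le3$.
C.~C.~Squier \cite{sq} found an invariant Hermitian form for the reduced
Burau representation $\beta\colon B_4\to\GL_3(\Z[t^{\pm1}])$.
It satisfies (2), and we obtain the next result (Theorem \ref{thm:burau}).

\begin{thme}
The group $\beta(B_4)$ has the Haagerup property.
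\end{thme}

The faithfulness of $\beta$ was a long-standing problem.
A proof was announced in 2026 by V.~Bharathram, J.~S.~Birman and
T.~E.~Brendle \cite{bbb}. With it, Theorem B settles the four-strand case
(Theorem \ref{thm:braid} and Corollary \ref{cor:vn}).

\begin{thme}
Granted the faithfulness of $\beta$, the following groups have the
Haagerup property:
\begin{enumerate}
\item[{\rm(1)}] the braid group $B_4$;
\item[{\rm(2)}] $\Aut(\F_2)$ and the mapping class group of the sphere
with five punctures;
\item[{\rm(3)}] every group $G$ with a normal subgroup $N\cong\F_2$
such that $G/N$ is countable and has the Haagerup property.
\end{enumerate}
Their von Neumann algebras have the HAP, and the $L^p$-HAP for all
$1<p<\infty$.
\end{thme}

Theorems A and B are unconditional.
Faithfulness is used only in Theorem C, and we state it there as a hypothesis
because we have not been able to consult \cite{bbb} or check its proof.
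The case $n\ge5$ is not settled here (see Remark \ref{rem:five}).

The closest earlier work is that of E.~Guentner, N.~Higson and
S.~Weinberger \cite{ghw}.
They combine the actions of a linear group over a family of completions
of its field of coefficients.
For $3\times3$ matrices these are actions on spaces of rank two,
which do not give the Haagerup property.
Our strategy is to specialize only at points of the unit torus,
where the invariant form brings the rank down to at most one.
The price is that the resulting actions need not be jointly proper:
infinitely many Laurent polynomials are uniformly bounded on $\T^d$.

We make up for this in the region where $H$ is definite.
There $U(H)$ consists of smooth maps into a compact group,
and their Dirichlet energy is conditionally negative definite.
Bounded energy makes a set precompact in that region.
On the other hand, a non-zero integral polynomial has Mahler measure at
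least one, so it can be very small in that region only if it is large
elsewhere, and the hyperbolic actions detect this.
The two conditionally negative definite functions used here are classical.
The first is a variant of the kernel of J.~Faraut and K.~Harzallah \cite{fh},
and the second comes from the energy representation of groups of smooth
maps \cite{ah,ggv}.
Our contribution is to couple them through the Mahler measure.

\section{Preliminaries}

We begin with the group form of the property.
A function $\psi\colon\Gamma\to[0,\infty)$ on a group $\Gamma$ is
\emph{conditionally negative definite} (c.n.d.) if $\psi(e)=0$,
$\psi(g^{-1})=\psi(g)$ for $g\in\Gamma$, and
\[
\sum_{i,j}c_ic_j\,\psi(g_i^{-1}g_j)\le0
\]
for all finite families of elements $g_i\in\Gamma$ and real numbers $c_i$
with $\sum_ic_i=0$.
This holds whenever there is a map $F$ from $\Gamma$ to a Hilbert space with
\begin{equation}\label{eq:cnd}
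\psi(g^{-1}h)=\|F(g)-F(h)\|^2\quad\text{for } g,h\in\Gamma.
\end{equation}
Sums of c.n.d.\ functions are c.n.d., and so are integrals of them,
when finite.

\begin{definition}[see \cite{aw,book}]
A countable group $\Gamma$ has the \emph{Haagerup property} if it admits a
c.n.d.\ function $\psi$ which is \emph{proper}, that is,
$\{g\in\Gamma\mid\psi(g)\le r\}$ is finite for every $r>0$.
\end{definition}

The property passes to subgroups and to finite direct products.
It also passes from a subgroup of finite index to the whole group
\cite[Chapter 6]{book}.
The link with operator algebras is given by the next two results.

\begin{theorem}[\cite{cho}]\label{thm:choda}
A countable group $\Gamma$ has the Haagerup property if and only if
its von Neumann algebra $L(\Gamma)$ has the HAP.
\end{theorem}

A von Neumann algebra $M$ has the \emph{$L^p$-HAP} if the identity operator
of $L^p(M)$ is a strong limit of contractive completely positive
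compact operators.

\begin{theorem}[\cite{ot2}]\label{thm:ot}
Let $1<p<\infty$. A von Neumann algebra has the HAP if and only if it has the
$L^p$-HAP.
\end{theorem}

We write $m$ for the Haar probability measure of $\T^d$,
and $\log^+x:=\max(\log x,0)$.
For a complex matrix $a$, we denote by $\|a\|$ its operator norm and by
$\|a\|_{\mathrm{HS}}$ its Hilbert--Schmidt norm.
The only arithmetic input of the paper is the following fact on the
Mahler measure \cite{ma}. We include its short proof.

\begin{lemma}\label{lem:mahler}
Let $f\in\C[t_1^{\pm1},\dots,t_d^{\pm1}]$ be non-zero.
Then $\log|f|\in L^1(\T^d,m)$.
If moreover $f\in R_d$, then $\int_{\T^d}\log|f|\,dm\ge0$.
\end{lemma}

\begin{proof}
The function $\log|f|$ is bounded above, so its integral is defined in
$[-\infty,\infty)$ and may be computed one variable at a time.
Let $f_1(t_2,\dots,t_d)\ne0$ be the coefficient of the highest power of
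$t_1$ in $f$. Jensen's formula gives
\[
\int_\T\log|f(z_1,\dots,z_d)|\,dz_1\ge\log|f_1(z_2,\dots,z_d)|.
\]
By induction on $d$, we get $\int\log|f|\,dm\ge\log|c|$, where $c\neq0$ is
the coefficient of the lexicographically largest monomial of $f$.
This proves integrability. If $f\in R_d$, then $|c|\ge1$.
\end{proof}

\section{Haagerup approximation property and Hermitian forms}

In this section we prove the following theorem.

\begin{theorem}\label{thm:main}
Let $H$ be a Hermitian form of size $n$ satisfying conditions
{\rm(1)} and {\rm(2)} of Theorem {\rm A}.
Then $U(H)$ has the Haagerup property.
\end{theorem}

We fix such a form $H$ and put $\Gamma:=U(H)$.
The proper function will be a sum $\psi_1+\psi_2$,
where $\psi_1$ comes from the points at which $H$ is indefinite
and $\psi_2$ from a region in which it is definite.

\subsection{Normalization of the form}

The open set $\Omega:=\{z\in\T^d\mid\det H(z)\ne0\}$ has full measure
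by Lemma \ref{lem:mahler}. For $z\in\Omega$ we set
\[
S(z):=|H(z)|^{1/2},\quad
J(z):=H(z)|H(z)|^{-1},\quad
\kappa(z):=\|S(z)\|\,\|S(z)^{-1}\|.
\]
These are continuous functions on $\Omega$.
The matrix $J(z)$ is a self-adjoint unitary, and $H=SJS$.
For a self-adjoint unitary $J\in\M_n(\C)$, we write
$U(J):=\{a\in\GL_n(\C)\mid a^*Ja=J\}$.
For $g\in\Gamma$ and $z\in\Omega$, put
\[
\tg(z):=S(z)g(z)S(z)^{-1}.
\]
Then $\tg^{\,*}J\tg=S^{-1}g^*HgS^{-1}=J$.
Hence $g\mapsto\tg(z)$ is a homomorphism from $\Gamma$ to $U(J(z))$, and
\begin{equation}\label{eq:compare}
\kappa(z)^{-1}\|g(z)\|\le\|\tg(z)\|\le\kappa(z)\|g(z)\|.
\end{equation}
The function $\kappa$ may be unbounded near the points where $H$ degenerates.
The next lemma shows that this does no harm.

\begin{lemma}\label{lem:kappa}
One has $\kappa\ge1$ and $\log\kappa\in L^1(\T^d,m)$.
\end{lemma}

\begin{proof}
The number $\kappa(z)^2$ is the ratio of the largest to the smallest
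eigenvalue of $|H(z)|$. Therefore
\[
1\le\kappa(z)^2\le\frac{\|H(z)\|^n}{|\det H(z)|}.
\]
The numerator is bounded, and Lemma \ref{lem:mahler} applies to $\det H$.
\end{proof}

\subsection{A conditionally negative definite function from the indefinite fibers}

For an invertible complex matrix $a$, we put
\[
\ell(a):=\log\frac{\|a\|+\|a\|^{-1}}{2}.
\]
The following lemma is well known (cf.\ \cite{fh}).

\begin{lemma}\label{lem:rankone}
Let $J\in\M_n(\C)$ be a self-adjoint unitary such that $\ker(J-1)$ or
$\ker(J+1)$ has dimension at most one.
Then $\ell$ is c.n.d.\ on $U(J)$, and
\begin{equation}\label{eq:ell}
0\le\ell(a)\le\log\|a\|\le\ell(a)+\log2\quad\text{for } a\in U(J).
\end{equation}
\end{lemma}

\begin{proof}
Since $|\det a|=1$, we have $\|a\|\ge1$, and \eqref{eq:ell} follows.
If $J=\pm1$, then $U(J)=U(n)$ and $\ell$ vanishes on it.
Otherwise, after a change of sign and a unitary conjugation,
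we may assume that $n\ge2$ and $J=\diag(1,\dots,1,-1)$.

By the Cartan decomposition, each $a\in U(J)$ can be written as
\[
a=k_1\left(1_{n-2}\oplus
\begin{pmatrix}\cosh r&\sinh r\\ \sinh r&\cosh r\end{pmatrix}\right)k_2
\]
with $r\ge0$ and $k_1,k_2\in U(n-1)\times U(1)$.
Thus $\|a\|=e^r$ and $|a_{nn}|=\cosh r$, so that $\ell(a)=\log|a_{nn}|$.

Write the last column of $a$ as $a_{nn}(w_a,1)$ with $w_a\in\C^{n-1}$.
The $(n,n)$ entry of the relation $a^*Ja=J$ reads
$|a_{nn}|^2(1-\|w_a\|^2)=1$. In particular $\|w_a\|<1$.
For $a,b\in U(J)$, the equality $a^{-1}=Ja^*J$ gives
\[
(a^{-1}b)_{nn}=\overline{a_{nn}}\,b_{nn}\bigl(1-\langle w_b,w_a\rangle\bigr).
\]
Expanding the logarithms, we obtain
\begin{align*}
\ell(a^{-1}b)
&=\log|1-\langle w_b,w_a\rangle|
-\tfrac12\log(1-\|w_a\|^2)-\tfrac12\log(1-\|w_b\|^2)\\
&=\sum_{k=1}^\infty\frac1{2k}
\Bigl(\|w_a\|^{2k}+\|w_b\|^{2k}
-2\operatorname{Re}\bigl(\langle w_b,w_a\rangle^k\bigr)\Bigr)\\
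&=\sum_{k=1}^\infty\frac1{2k}\,\|w_a^{\otimes k}-w_b^{\otimes k}\|^2.
\end{align*}
This is \eqref{eq:cnd} with $F(a)=\bigl((2k)^{-1/2}w_a^{\otimes k}\bigr)_{k\ge1}$.
\end{proof}

By condition (1), the lemma applies to $J(z)$ for every $z\in\Omega$.
We define
\[
\psi_1(g):=\int_\Omega\ell(\tg(z))\,dm(z)\quad\text{for } g\in\Gamma,
\]
and put $C_1:=\int_\Omega\log(2\kappa)\,dm$,
which is finite by Lemma \ref{lem:kappa}.

\begin{lemma}\label{lem:psi1}
The function $\psi_1$ is finite and c.n.d.\ on $\Gamma$. Moreover,
\begin{equation}\label{eq:growth}
\int_{\T^d}\log^+\|g(z)\|\,dm(z)\le\psi_1(g)+C_1\quad\text{for } g\in\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:compare} and \eqref{eq:ell}, we have
\[
0\le\ell(\tg(z))\le\log\kappa(z)+\log\|g(z)\|.
\]
Since $g$ is bounded on $\T^d$, the integral $\psi_1(g)$ is finite.
For each $z\in\Omega$, the function $g\mapsto\ell(\tg(z))$ is c.n.d.\ by
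Lemma \ref{lem:rankone}. Hence so is $\psi_1$.

The same two inequalities give
\[
\log\|g(z)\|\le\ell(\tg(z))+\log(2\kappa(z)).
\]
The right-hand side is non-negative, so it also dominates $\log^+\|g(z)\|$.
Integration yields \eqref{eq:growth}.
\end{proof}

\subsection{A conditionally negative definite function from the definite fibers}

We use angular coordinates $z=(e^{i\theta_1},\dots,e^{i\theta_d})$
and write $\partial_j:=\partial/\partial\theta_j$.
By condition (2) and continuity, there is a closed cube $I\subset\T^d$ in
these coordinates, of measure $\delta:=m(I)\in(0,1)$,
such that $H$ is definite on a connected neighborhood of $I$.
On that neighborhood $S=(\pm H)^{1/2}$ is smooth and $J=\pm1$.
Thus, for each $g\in\Gamma$, the restriction of $\tg$ to $I$ is a smooth map
into the compact group $U(n)$. We define
\[
\psi_2(g):=\sum_{j=1}^d\int_I\|\partial_j\tg(z)\|_{\mathrm{HS}}^2\,dm(z)
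\quad\text{for } g\in\Gamma.
\]

\begin{lemma}\label{lem:psi2}
The function $\psi_2$ is c.n.d.\ on $\Gamma$.
\end{lemma}

\begin{proof}
Equip $\M_n(\C)$ with the Hilbert--Schmidt inner product and put
\[
F(g):=\bigl((\partial_j\tg)\,\tg^{\,-1}\bigr)_{j=1}^d
\in L^2(I;\M_n(\C))^d.
\]
For $g,h\in\Gamma$, we have
\[
\partial_j(\tg^{\,-1}\wth)
=\tg^{\,-1}\Bigl((\partial_j\wth)\,\wth^{-1}
-(\partial_j\tg)\,\tg^{\,-1}\Bigr)\wth .
\]
Since $\tg(z)$ and $\wth(z)$ are unitary for $z\in I$, it follows that
\[
\psi_2(g^{-1}h)=\|F(g)-F(h)\|^2.\qedhere
\]
\end{proof}

Consider the following metric on $\Gamma$:
\[
\rho(g,h):=\left(\frac1\delta\int_I\|g(z)-h(z)\|^2\,dm(z)\right)^{1/2}.
\]

\begin{lemma}\label{lem:compact}
For every $r>0$, the set $\{g\in\Gamma\mid\psi_2(g)\le r\}$
is totally bounded with respect to $\rho$.
\end{lemma}

\begin{proof}
The maps $\tg|_I$ with $\psi_2(g)\le r$ are unitary valued, and their
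gradients are bounded in $L^2$.
So they form a bounded subset of the Sobolev space $W^{1,2}(I;\M_n(\C))$.
By the Rellich theorem, this set is relatively compact in $L^2(I;\M_n(\C))$.
Now $g=S^{-1}\tg S$, and $S^{\pm1}$ are bounded on $I$.
Hence the maps $g|_I$ also form a relatively compact subset of
$L^2(I;\M_n(\C))$.
\end{proof}

\subsection{Properness}

The next lemma connects the two functions.
It says that the sublevel sets of $\psi_1$ are uniformly discrete for $\rho$,
although $\rho$ only sees the cube $I$,
where the integrand of $\psi_1$ vanishes.

\begin{lemma}\label{lem:separate}
Put $C_2:=2C_1+\log2$. For distinct elements $g,h\in\Gamma$, one has
\[
\rho(g,h)\ge\exp\left(-\frac{\psi_1(g)+\psi_1(h)+C_2}{\delta}\right).
\]
\end{lemma}

\begin{proof}
Let $f\in R_d$ be a non-zero entry of $g-h$.
Then $|f(z)|\le\|g(z)-h(z)\|$ for all $z\in\T^d$.
By Lemma \ref{lem:mahler},
\begin{equation}\label{eq:split}
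0\le\int_{\T^d}\log|f|\,dm
\le\int_I\log|f|\,dm+\int_{\T^d}\log^+\|g-h\|\,dm .
\end{equation}
The concavity of the logarithm gives
\begin{equation}\label{eq:inside}
\int_I\log|f|\,dm
\le\frac\delta2\log\left(\frac1\delta\int_I|f|^2\,dm\right)
\le\delta\log\rho(g,h).
\end{equation}
For the last term of \eqref{eq:split}, we use
\[
\log^+\|g-h\|\le\log2+\log^+\|g\|+\log^+\|h\|
\]
together with \eqref{eq:growth}, and obtain
\begin{equation}\label{eq:outside}
\int_{\T^d}\log^+\|g-h\|\,dm\le\psi_1(g)+\psi_1(h)+C_2.
\end{equation}
Substituting \eqref{eq:inside} and \eqref{eq:outside} into \eqref{eq:split}
gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:psi1} and \ref{lem:psi2}, the function
$\psi:=\psi_1+\psi_2$ is c.n.d.\ on $\Gamma$.
Let $r>0$ and $K:=\{g\in\Gamma\mid\psi(g)\le r\}$.
Since $\psi_1$ and $\psi_2$ are non-negative, both are at most $r$ on $K$.
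By Lemma \ref{lem:compact}, the metric space $(K,\rho)$ is totally bounded.
By Lemma \ref{lem:separate}, any two distinct points of it are at distance at
least $\exp(-(2r+C_2)/\delta)$.
Therefore $K$ is finite, and $\psi$ is proper.
\end{proof}

An invertible self-adjoint matrix of size at most three cannot have both two
positive and two negative eigenvalues. This gives the following special case.

\begin{corollary}\label{cor:three}
Let $H$ be a Hermitian form of size at most three which is definite at some
point of $\T^d$. Then $U(H)$ has the Haagerup property.
\end{corollary}

\section{Haagerup approximation property and braid groups}

We now apply Corollary \ref{cor:three} to $B_4$ and to the groups
related to it.

\subsection{The Burau representation}

Let $\sigma_1,\sigma_2,\sigma_3$ be the Artin generators of $B_4$.
The reduced Burau representation $\beta\colon B_4\to\GL_3(\Z[t^{\pm1}])$
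sends them respectively to
\[
\begin{pmatrix}-t&1&0\\0&1&0\\0&0&1\end{pmatrix},\quad
\begin{pmatrix}1&0&0\\t&-t&1\\0&0&1\end{pmatrix},\quad
\begin{pmatrix}1&0&0\\0&1&0\\0&t&-t\end{pmatrix}.
\]
Following \cite{sq}, we introduce a variable $s$ with $t=s^2$ and put
\[
H:=\begin{pmatrix}s+s^{-1}&-1&0\\-1&s+s^{-1}&-1\\0&-1&s+s^{-1}\end{pmatrix},
\quad D:=\diag(1,s,s^2).
\]
The map $\iota\colon\GL_3(\Z[t^{\pm1}])\to\GL_3(\Z[s^{\pm1}])$ defined by
$\iota(g)(s):=D^{-1}g(s^2)D$ is an injective homomorphism.

\begin{lemma}[\cite{sq}]\label{lem:squier}
The matrix $H$ is a Hermitian form which is positive definite at $s=1$,
and $\iota(\beta(B_4))\subset U(H)$.
\end{lemma}

\begin{proof}
At $s=e^{i\theta}$, the matrix $H$ is real symmetric with eigenvalues
$2\cos\theta$ and $2\cos\theta\pm\sqrt2$.
It is therefore positive definite for $|\theta|<\pi/4$.

Let $E_j$ be the $j$-th diagonal matrix unit.
Comparing entries, we find $\iota(\beta(\sigma_j))=1-sE_jH$.
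For $|s|=1$, we have $E_jHE_j=(s+\bar s)E_j$, and so
\[
(1-sE_jH)^*H(1-sE_jH)
=H-(s+\bar s)HE_jH+HE_jHE_jH=H.
\]
Thus the images of the generators lie in $U(H)$.
\end{proof}

\begin{theorem}\label{thm:burau}
The group $\beta(B_4)$ has the Haagerup property.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:squier}, it embeds into $U(H)$,
and Corollary \ref{cor:three} applies to $H$.
\end{proof}

\subsection{The groups $B_4$ and $\Aut(\F_2)$}

The main theorem of \cite{bbb} asserts that the homomorphism $\beta$ above
is injective.
We also use the following classical facts.
The center $Z$ of $B_4$ is infinite cyclic, generated by
$(\sigma_1\sigma_2\sigma_3)^4$.
The quotient $B_4/Z$ is isomorphic to a subgroup of index two in
$\Aut(\F_2)$ \cite{dfg}.
It is also isomorphic to the stabilizer of one puncture in the mapping class
group of the sphere with five punctures, which has index five
\cite[Chapter 9]{fm}.

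\begin{theorem}\label{thm:braid}
Granted the injectivity of $\beta$, the following groups have the
Haagerup property:
\begin{enumerate}
\item[{\rm(1)}] $B_4$;
\item[{\rm(2)}] $\Aut(\F_2)$ and the mapping class group of the sphere with
five punctures;
\item[{\rm(3)}] every group $G$ with a normal subgroup $N\cong\F_2$
such that $G/N$ is countable and has the Haagerup property.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We have $B_4\cong\beta(B_4)$, so this is Theorem \ref{thm:burau}.

(2) Let $B_4'$ be the kernel of the homomorphism $B_4\to\Z$ which sends each
$\sigma_j$ to $1$. It has the Haagerup property by (1).
The generator of $Z$ is sent to $12$.
Hence $B_4'\cap Z$ is trivial, and $B_4'$ embeds into $B_4/Z$ with index $12$.
Consequently both groups in (2) contain a copy of $B_4'$ of finite index.

(3) Conjugation on $N$ and the quotient map define a homomorphism
\[
G\longrightarrow\Aut(N)\times G/N .
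\]
Its kernel is the center of $N$, which is trivial.
The target has the Haagerup property by (2), and hence so does $G$.
\end{proof}

\subsection{The associated von Neumann algebras}

\begin{corollary}\label{cor:vn}
Let $\Gamma$ be a subgroup of $U(H)$ for a form $H$ as in
Theorem \ref{thm:main}, for instance $\Gamma=\beta(B_4)$.
Then $L(\Gamma)$ has the HAP, and the $L^p$-HAP for all $1<p<\infty$.
Granted the injectivity of $\beta$, the same holds for every group in
Theorem \ref{thm:braid}.
\end{corollary}

\begin{proof}
Combine Theorems \ref{thm:main} and \ref{thm:braid} with
Theorems \ref{thm:choda} and \ref{thm:ot}.
\end{proof}

In particular, the second statement covers the crossed product
\[
L(\F_2)\rtimes Q=L(\F_2\rtimes Q)
\]
for every action, by group automorphisms of $\F_2$,
of a countable group $Q$ with the Haagerup property.
The analogous statement for $L(\Z^2)$ fails for $Q=\SL_2(\Z)$.

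\begin{remark}
Allowing several variables in Theorem \ref{thm:main} weakens what is needed
from \cite{bbb}.
The reduced Gassner representation of the pure braid group $P_4$ takes values
in $\GL_3(R_4)$.
It preserves a non-degenerate Hermitian form \cite{lo},
which is definite on an open subset of $\T^4$ \cite[Section 2]{dm}.
By Corollary \ref{cor:three}, its image has the Haagerup property.
Since $P_4$ has finite index in $B_4$, the conclusions of
Theorem \ref{thm:braid} already follow from the faithfulness of the Gassner
representation of $P_4$.
This is implied by the faithfulness of $\beta$,
because the Gassner representation specializes to $\beta|_{P_4}$.
\end{remark}

\begin{remark}\label{rem:five}
The argument stops at four strands for two reasons.
The Burau representation of $B_n$ is not faithful for $n\ge5$ \cite{bi}.
Moreover, Squier's form for $B_5$ has the eigenvalues
$2\cos\theta-2\cos(k\pi/5)$ for $1\le k\le4$.
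It thus has signature $(2,2)$ when $2\pi/5<\theta<3\pi/5$,
and condition (1) of Theorem A fails.
We do not know whether $B_5$ has the Haagerup property.
\end{remark}

\begin{thebibliography}{GHW}

\bibitem[AW]{aw}
C. A. Akemann and M. E. Walter;
\textit{Unbounded negative definite functions.}
Canad. J. Math. \textbf{33} (1981), 862--871.

\bibitem[AH]{ah}
S. Albeverio and R. H{\o}egh-Krohn;
\textit{The energy representation of Sobolev--Lie groups.}
Compositio Math. \textbf{36} (1978), 37--51.

\bibitem[BBB]{bbb}
V. Bharathram, J. S. Birman and T. E. Brendle;
\textit{The Burau representation of the braid group is faithful for $n=4$.}
Preprint, 2026.

\bibitem[Bi]{bi}
S. Bigelow;
\textit{The Burau representation is not faithful for $n=5$.}
Geom. Topol. \textbf{3} (1999), 397--404.

\bibitem[CS]{cs}
M. Caspers and A. Skalski;
\textit{The Haagerup property for arbitrary von Neumann algebras.}
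arXiv:1312.1491.

\bibitem[C+]{book}
P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette;
\textit{Groups with the Haagerup property.}
Progress in Mathematics, \textbf{197}. Birkh\"auser, Basel, 2001.

\bibitem[Ch]{cho}
M. Choda;
\textit{Group factors of the Haagerup type.}
Proc. Japan Acad. Ser. A Math. Sci. \textbf{59} (1983), 174--177.

\bibitem[CSV]{csv}
Y. Cornulier, Y. Stalder and A. Valette;
\textit{Proper actions of wreath products and generalizations.}
Trans. Amer. Math. Soc. \textbf{364} (2012), 3159--3184.

\bibitem[DM]{dm}
P. Deligne and G. D. Mostow;
\textit{Monodromy of hypergeometric functions and non-lattice integral monodromy.}
Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

\bibitem[DFG]{dfg}
J. L. Dyer, E. Formanek and E. K. Grossman;
\textit{On the linearity of automorphism groups of free groups.}
Arch. Math. \textbf{38} (1982), 404--409.

\bibitem[FH]{fh}
J. Faraut and K. Harzallah;
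\textit{Distances hilbertiennes invariantes sur un espace homog\`ene.}
Ann. Inst. Fourier \textbf{24} (1974), no. 3, 171--217.

\bibitem[FM]{fm}
B. Farb and D. Margalit;
\textit{A primer on mapping class groups.}
Princeton University Press, Princeton, 2012.

\bibitem[GGV]{ggv}
I. M. Gelfand, M. I. Graev and A. M. Vershik;
\textit{Representations of the group of smooth mappings of a manifold $X$
into a compact Lie group.}
Compositio Math. \textbf{35} (1977), 299--334.

\bibitem[GHW]{ghw}
E. Guentner, N. Higson and S. Weinberger;
\textit{The Novikov conjecture for linear groups.}
Publ. Math. IH\'ES \textbf{101} (2005), 243--268.

\bibitem[Ha]{haa}
U. Haagerup;
\textit{An example of a nonnuclear $C^*$-algebra, which has the metric
approximation property.}
Invent. Math. \textbf{50} (1978/79), 279--293.

\bibitem[Hae]{hae}
T. Haettel;
\textit{Virtually cocompactly cubulated Artin--Tits groups.}
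Int. Math. Res. Not. (2021), 2919--2961.

\bibitem[Jo]{jol}
P. Jolissaint;
\textit{Haagerup approximation property for finite von Neumann algebras.}
J. Operator Theory \textbf{48} (2002), 549--571.

\bibitem[Lo]{lo}
D. D. Long;
\textit{On the linear representation of braid groups.}
Trans. Amer. Math. Soc. \textbf{311} (1989), 535--560.

\bibitem[Ma]{ma}
K. Mahler;
\textit{On some inequalities for polynomials in several variables.}
J. London Math. Soc. \textbf{37} (1962), 341--344.

\bibitem[OT1]{ot1}
R. Okayasu and R. Tomatsu;
\textit{Haagerup approximation property for arbitrary von Neumann algebras.}
arXiv:1312.1033.

\bibitem[OT2]{ot2}
R. Okayasu and R. Tomatsu;
\textit{Haagerup approximation property and positive cones associated with a
von Neumann algebra.}
arXiv:1403.3971.

\bibitem[Sch]{sch}
T. Schick;
\textit{Finite group extensions and the Baum--Connes conjecture.}
Geom. Topol. \textbf{11} (2007), 1767--1775.

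\bibitem[Sq]{sq}
C. C. Squier;
\textit{The Burau representation is unitary.}
Proc. Amer. Math. Soc. \textbf{90} (1984), 199--202.

\end{thebibliography}

\end{document}
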